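\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\OK}{\mathcal O_K}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\brho}{\overline\rho}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Frob}{Frob}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}

\title{On the generalized Fermat equation $x^{2k}+y^{3m}=z^{5n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $x^{2k}+y^{3m}=z^{5n}$ has no solution in non-zero coprime integers when $k\geq2$, $n$ is a prime greater than $37$ and $m$ is a prime greater than an effectively computable absolute constant. It follows that there are only finitely many such solutions as $k,m,n\geq2$ all vary. The proof compares a Frey elliptic curve with a Frey curve of genus two, and uses a theorem of Lemos and the geometry of $X(5)$ in the cases of complex multiplication.
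\end{abstract}

\maketitle

\section{Introduction}

Darmon and Granville \cite{DG} proved that the generalized Fermat equation
\begin{equation}\label{eq:GFE}
x^r\pm y^s=\pm z^t
\end{equation}
has finitely many coprime solutions for each fixed signature $(r,s,t)$ with $1/r+1/s+1/t<1$. Beal's conjecture predicts that there are none with $xyz\neq0$ when $r,s,t\geq3$; the known cases are surveyed in \cite{BCDY}. The theorem of Darmon and Granville for $(r,s,t)$ also controls all the multiples $(rk,sm,tn)$ at once. It says nothing of this kind about the multiples of $(2,3,5)$, because
\begin{equation}\label{eq:ico}
a^2+b^3=c^5
\end{equation}
has infinitely many coprime solutions \cite{Edwards}. These multiples are our subject. We call a solution \emph{primitive} if its entries are non-zero and pairwise coprime.

\begin{thm}\label{thm:main}
There is an effectively computable absolute constant $p_0$ with the following property. Let $k,m,n\geq2$ be integers. If $m$ has a prime factor greater than $p_0$ and $n$ has a prime factor greater than $37$, then
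\begin{equation}\label{eq:main}
x^{2k}\pm y^{3m}=\pm z^{5n}
\end{equation}
has no primitive solution. Moreover, \eqref{eq:main} has only finitely many primitive solutions $(x,y,z,k,m,n)$ with $k,m,n\geq2$.
\end{thm}

Thus Beal's conjecture holds for all but finitely many signatures $(2k,3m,5n)$ with $k,m,n\geq 2$. The exponent $k$ plays only a small role, as the following more precise statement shows.

\begin{thm}\label{thm:precise}
Let $p>p_0$ and $\ell>37$ be primes. If $(a,b,c)$ is a primitive solution of \eqref{eq:ico} in which $b$ is a $p$-th power and $c$ is an $\ell$-th power, then $a\equiv\pm6\pmod{18}$.
\end{thm}

The equation $x^2+y^3=z^{5n}$ has been solved for $n=2,3,5$ by Brown \cite{Brown}, Siksek and Stoll \cite{SS}, and Freitas and Stoll \cite{FSt}. For varying exponents, each pair among $2,3,5$ has its own Frey curve: see \cite{FNS} for the signature $(2,3,p)$, \cite{CKV} for $(2,5,p)$ and \cite{PV} for $(3,5,p)$. None of these three families is solved by the modular method, in part because the trivial solutions give forms with complex multiplication. The result closest in shape to ours is that of Anni and Siksek \cite{AS} on the multiples $(2k,2m,r)$ of $(2,2,r)$ for primes $r\leq 13$. A proof of the $abc$ conjecture has very recently been announced by OpenAI (see \cite[\S5]{H10}). That conjecture implies the finiteness in Theorem \ref{thm:main}, although its statement supplies no computable bound. We make no use of it.

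We play the Frey curves of signatures $(2,3,\ell)$ and $(2,5,p)$ against each other. The first restricts the solution modulo $3$, $7$ and $11$. The second leads to Hilbert newforms over $\QQ(\sqrt5)$, which we never compute. Instead we reduce them modulo $\sqrt5$ and descend to $\QQ$, following the \emph{Legendre descent} of Billerey, Chen, Dieulefait and Freitas \cite{BCDF}. The simultaneous use of several Frey curves goes back to Bugeaud, Mignotte and Siksek \cite{BMS}.

The results have three limitations. We have not evaluated $p_0$. The last assertion of Theorem \ref{thm:main} uses \cite{DG} and so is not effective. Finally, we cannot remove the classes $\pm6$ modulo $18$ from Theorem \ref{thm:precise}; the obstruction comes from $3^2-2^3=1$ and is described in Section \ref{sec:proof}.

Section \ref{sec:prelim} collects the results that we quote. Section \ref{sec:frey} introduces the Frey curves and establishes their properties. Theorem \ref{thm:precise} is proved in Section \ref{sec:proof}, apart from two cases of complex multiplication which are treated in Section \ref{sec:CM}. In Section \ref{sec:small} we add the small exponents and deduce Theorem \ref{thm:main}. The Appendix contains the numerical data, which consist of point counts over fields with at most $11$ elements and a few coefficients of classical newforms of level $32$.

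\section{Preliminaries}\label{sec:prelim}

We write $K=\QQ(\sqrt5)$ and $\fr=\sqrt5\,\OK$, and we let $\omega$ be the mod $5$ cyclotomic character. Its restriction to $G_K$ is quadratic. The primes $2,3,7$ are inert in $K$ and $11$ splits. Traces of Frobenius and Hecke eigenvalues are denoted by $a_q$ or $a_\fq$. All Hilbert newforms are over $K$, of parallel weight $2$ and trivial character. Their Galois representations form strictly compatible systems \cite{Carayol,Taylor}, and their eigenvalues at good primes satisfy $|a_\fq|\leq2\sqrt{N\fq}$ in every embedding \cite{Blasius}. The phrase ``$p$ is large'' means that $p$ exceeds an effectively computable absolute constant.

\begin{prop}[Freitas, Naskr\k{e}cki and Stoll {\cite[\S2]{FNS}}]\label{prop:FNS}
Let $\ell>37$ be a prime and let $a,b$ be coprime integers such that $a^2+b^3$ is an $\ell$-th power different from $0,\pm1$. Let $E$ be the curve $Y^2=X^3+3bX-2a$. Then $E^{(d)}[\ell]\simeq F[\ell]$ for a quadratic twist $E^{(d)}$ with $d\mid6$ and one of the following curves $F$.
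\[
\begin{array}{l|l|c|c}
F&\text{equation}&|a_7(F)|&|a_{11}(F)|\\ \hline
27a1&Y^2+Y=X^3-7&1&0\\
54a1&Y^2+XY=X^3-X^2+12X+8&1&3\\
96a1&Y^2=X^3+X^2-2X&4&4\\
288a1&Y^2=X^3+3X&0&0\\
864a1&Y^2=X^3-3X+6&3&3\\
864b1&Y^2=X^3-24X+48&3&6\\
864c1&Y^2=X^3+24X-16&1&2
\end{array}
\]
\end{prop}

The irreducibility of $E[\ell]$, which is needed in \cite{FNS}, holds by \cite{Mazur} because $j(E)\notin\ZZ$. We shall also use that $a_5(27a1)=0$ and $a_5(54a1)=3$.

The next result rests on the formal immersion method of Mazur, as developed by Darmon and Merel \cite{DM} and by Ellenberg \cite{Ellenberg}.

\begin{prop}[Lemos \cite{Lemos}]\label{prop:Lemos}
Let $E/\QQ$ be an elliptic curve without complex multiplication. Suppose that for some prime $q$ the image of $G_\QQ$ on $E[q]$ lies in the normalizer of a split Cartan subgroup. Then the image of $G_\QQ$ on $E[\ell]$ is $\GL_2(\FF_\ell)$ for every prime $\ell>37$.
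\end{prop}

\begin{prop}[Khare and Thorne {\cite[Theorem 1.1]{KT}}]\label{prop:KT}
Let $\rho:G_K\to\GL_2(\overline\QQ_5)$ be continuous, almost everywhere unramified, and de Rham with Hodge--Tate weights $\{0,1\}$. If $\brho$ is modular and its restriction to $G_{\QQ(\zeta_5)}$ is absolutely irreducible, then $\rho$ is modular.
\end{prop}

\begin{prop}[Fujiwara, Jarvis, Rajaei \cite{Fujiwara,Jarvis,Rajaei}]\label{prop:LL}
Let $f$ be a Hilbert newform of level $\mathfrak m\mathfrak n$, with $\mathfrak n$ squarefree and prime to $\mathfrak m$. Let $\brho$ be a residual representation of $f$ in characteristic $p\geq7$. Suppose that $\brho$ is absolutely irreducible and finite flat at each $\fq\mid\mathfrak n$ (for $\fq\nmid p$ this means unramified). Then $\brho$ arises from a Hilbert newform of level dividing $\mathfrak m$.
\end{prop}

\begin{prop}[Khare and Wintenberger \cite{KW}, Edixhoven \cite{Edixhoven}]\label{prop:Serre}
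Let $\brho:G_\QQ\to\GL_2(\overline\FF_5)$ be odd and irreducible, with prime-to-$5$ conductor $N$ and with determinant a power of $\omega$. Then a twist of $\brho$ by a power of $\omega$ arises from a newform on $\Gamma_0(N)$ of weight $2$, $4$ or $6$.
\end{prop}

We end with an elementary observation.

\begin{lem}\label{lem:swan}
Consider a two-dimensional representation of the Galois group of a $2$-adic field, in odd characteristic and with unramified determinant. If its Swan conductor is odd, then it is absolutely irreducible.
\end{lem}

\begin{proof}
Two characters with unramified product have the same Swan conductor.
\end{proof}

\section{Frey curves attached to $a^2+b^3=c^5$}\label{sec:frey}

Until the end of Section \ref{sec:CM} we fix primes $p,\ell>37$ and a primitive solution $(a,b,c)$ of \eqref{eq:ico} in which $b$ is a $p$-th power and $c$ is an $\ell$-th power. By Euler's results on $Y^2=X^3\pm1$, the equality $c=\pm1$ would force $b=-2$. Hence $|c|>1$.

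\subsection{The curve of signature $(2,3,\ell)$}
The curve
\[
E:Y^2=X^3+3bX-2a,\qquad \Delta(E)=-1728c^5,\qquad j(E)=1728\,b^3/c^5,
\]
has non-integral $j$-invariant, so it has no complex multiplication. At a prime $q\geq5$ its reduction is good if $q\nmid c$ and multiplicative otherwise. We fix $d$ and $F$ as in Proposition \ref{prop:FNS}. By \cite[Proposition 3]{KO}, for every prime $q\geq5$, including $q=\ell$, we have
\begin{equation}\label{eq:KO}
a_q(F)\equiv\begin{cases}a_q(E^{(d)})&\text{if }q\nmid c,\\ \pm(q+1)&\text{if }q\mid c\end{cases}\pmod\ell .
\end{equation}

\begin{lem}\label{lem:E}
The following hold.
\begin{enumerate}
\item If $q\in\{5,7,11,13\}$, then $q\nmid c$ and $a_q(E)=\pm a_q(F)$.
\item If $a$ is odd, then $F$ is $27a1$ or $54a1$.
\item If $F$ is $96a1$, then $3\mid c$.
\item If $F$ has conductor $864$, then $9\nmid a$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from \eqref{eq:KO} and the Hasse bound.

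Let $a$ be odd. If $c$ is even, then $v_2(j(E))<0$. Otherwise $2^p\mid b$, and one of the twists of $E$ by $\pm2$ has the model
\[
Y^2+Y=X^3+\frac{3b}4X+\frac{a'-1}4,\qquad a'=\pm a\equiv1\pmod4,
\]
which has good reduction at $2$. In both cases $E^{(d)}[\ell]\otimes\overline\FF_\ell$ is reducible at $2$. The last five curves in the table have conductor exponent $5$ at $2$, hence Swan conductor $3$. Lemma \ref{lem:swan} gives (2).

The curve $96a1$ has multiplicative reduction at $3$ with $v_3(\Delta)=2$, so the inertia group at $3$ acts on its $\ell$-torsion through a group of order $\ell$. This forces $v_3(j(E))<0$, which gives (3). If $9\mid a$, then $E$ has type III at $3$, so $E^{(d)}[\ell]$ is tamely ramified there. A curve of conductor $864$ is wildly ramified at $3$, which gives (4).
\end{proof}

\subsection{The curve of signature $(2,5,p)$}
For $\delta\in\{\pm1,\pm2\}$ we define
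\begin{align*}
C&:Y^2=\delta\,(X^5-5cX^3+5c^2X+2a),\\
E'&:Y^2=\delta\,X(X^2+2aX+c^5).
\end{align*}
The curve $C$ is the Frey curve of signature $(2,5,p)$ studied in \cite{CKV}. It is a twist of a curve used by Darmon \cite{Darmon}. The elliptic curve $E'$ will describe its reduction modulo $\fr$.

\begin{lem}\label{lem:Eprime}
The curve $E'$ is semistable at all odd primes. For a suitable $\delta$, its conductor exponent at $2$ is $1$ if $a$ is odd and $5$ if $a$ is even.
\end{lem}

\begin{proof}
Up to sign and powers of $2$, the invariants $\Delta$ and $c_4$ of $E'$ are $b^3c^{10}$ and $4a^2-3c^5$. They have no common odd prime factor. Also, $E'$ is $2$-isogenous to the twist by $\delta$ of
\begin{equation}\label{eq:isog}
Y^2=X(X^2-4aX-4b^3).
\end{equation}

Let $a$ be odd. We take $E'$ with $\delta=\pm2$ if $c$ is even, and the isogenous curve with $\delta=\pm1$ if $b$ is even. For one choice of sign we get a model $Y^2=X^3+AX^2+BX$ with $A\equiv1\pmod4$ and $32\mid B$. It is isomorphic to $Y^2+XY=X^3+\frac{A-1}4X^2+\frac B{16}X$, which has multiplicative reduction at $2$.

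Let $a$ be even. We take $E'$ with $\delta=1$ if $c\equiv3\pmod4$, and the isogenous curve with $\delta=2$ otherwise. We get a model $Y^2=X^3+AX^2+BX$ with $(A,B)=(2a,c^5)$ or $(-2a,-b^3)$, so that $4\mid A$ and $B\equiv3\pmod4$. Here $v_2(\Delta)=6$. After the substitution $X\mapsto X+1$, Tate's algorithm gives type III, so the conductor exponent is $5$.
\end{proof}

We fix such a $\delta$ and let $J$ be the Jacobian of $C$ over $K$. It has real multiplication by $K$, defined over $K$ (see \cite{TTV} and \cite[\S3]{CKV}). For each prime $\lambda$ of $K$ we therefore have a representation $\rho_{J,\lambda}:G_K\to\GL_2(K_\lambda)$ with cyclotomic determinant, and a semisimplified reduction $\brho_{J,\lambda}$. At a good prime $\fq$ the trace of Frobenius is an element $a_\fq(J)\in\OK$ independent of $\lambda$, and
\begin{equation}\label{eq:count}
N\fq+1-\#C(\OK/\fq)=\Tr_{K/\QQ}a_\fq(J)\equiv2a_\fq(J)\pmod\fr .
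\end{equation}
We fix a prime $\fp$ of $K$ above $p$.

\begin{lem}\label{lem:reduction}
Let $\fq\nmid10$. If $\fq\nmid b$, then $C$ has good reduction at $\fq$. If $\fq\mid b$, then $J$ has purely toric reduction and $J[p]$ is finite flat at $\fq$.
\end{lem}

\begin{proof}
The quintic has discriminant $2^45^5b^6$, which gives the first claim. Let $\fq\mid b$. In an unramified extension of $K_\fq$ we choose $\gamma$ with $\gamma^2=c$ and $a\equiv-\gamma^5$. Then
\[
X^5-5cX^3+5c^2X+2a=(X-2\gamma)(X^2+\gamma X-c)^2+2(a+\gamma^5),
\]
and the last term has valuation $v_\fq(a^2-c^5)=3v_\fq(b)$. The special fibre is thus a rational curve with two nodes, each of thickness $3v_\fq(b)$. So the N\'eron model has toric rank $2$ and geometric component group $(\ZZ/3v_\fq(b)\ZZ)^2$. Its $p$-torsion is quasi-finite and flat, and since $p\mid v_\fq(b)$ both fibres have order $p^4$. Hence it is finite.
\end{proof}

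Up to an unspecified quadratic twist, the next lemma is in \cite[\S4]{CKV}. We need the twist, so we give a direct proof.

\begin{lem}\label{lem:mod5}
The representation $\brho_{J,\fr}$ is the semisimplification of $(E'[5]\otimes\omega)|_{G_K}$.
\end{lem}

\begin{proof}
Let $\fq\nmid10bc$, let $\kappa=\OK/\fq$ and let $\chi$ be the quadratic character of $\kappa$. We define $\epsilon=\pm1$ by $N\fq\equiv\epsilon\pmod5$. For $u\in\kappa$ let $n(u)$ be the number of roots in $\kappa$ of $X^5-5cX^3+5c^2X-u$. The roots in $\overline\kappa$ are the elements $s+c/s$, where $s^5$ is a fixed root of $S^2-uS+c^5$.

Suppose that $u^2\neq4c^5$. If $\chi(u^2-4c^5)=1$, then $s+c/s\in\kappa$ exactly when $s\in\kappa^*$. If $\chi(u^2-4c^5)=-1$, then $s+c/s\in\kappa$ exactly when $s$ lies in the quadratic extension of $\kappa$ and has norm $c$. So we are extracting fifth roots in a cyclic group of order $N\fq-1$, or in a coset of a cyclic group of order $N\fq+1$. Therefore $n(u)\in\{0,5\}$ if $\chi(u^2-4c^5)=\epsilon$, and $n(u)=1$ otherwise. If $u^2=4c^5$, then $n(u)=3$ by the factorization in the previous proof. In all cases
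\[
2n(u)\equiv1-\epsilon\chi(u^2-4c^5)\pmod5 .
\]
The curve $Y^2=(u+2a)(u^2-4c^5)$ is isomorphic to \eqref{eq:isog}. Hence \eqref{eq:count} gives, modulo $\fr$,
\begin{align*}
4a_\fq(J)&\equiv-2\sum_un(u)\chi\bigl(\delta(u+2a)\bigr)\\
&\equiv\epsilon\sum_u\chi\bigl(\delta(u+2a)(u^2-4c^5)\bigr)=-\epsilon a_\fq(E').
\end{align*}
So $a_\fq(J)\equiv\omega(\Frob_\fq)a_\fq(E')$. The determinants agree as well, and the lemma follows from the theorems of Chebotarev and Brauer--Nesbitt.
\end{proof}

\begin{prop}\label{prop:modular}
If $E'[5]$ is irreducible over $\QQ$, then $J$ is modular.
\end{prop}

\begin{proof}
Being odd, $E'[5]$ is absolutely irreducible. If it were not so over $\QQ(\zeta_5)$, it would be induced from $K$. The inertia group at $5$ would then be tame, and its image would be generated by an element of trace zero, which has projective order $2$. But $E'$ is semistable at $5$, so the projective image of inertia has order divisible by $4$ or $6$. Hence $E'[5]$ is absolutely irreducible over $\QQ(\zeta_5)$. By Lemma \ref{lem:mod5}, the modularity of $E'$ \cite{BCDT} and quadratic base change, $\brho_{J,\fr}$ is modular. Proposition \ref{prop:KT} now applies.
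\end{proof}

The proof of the following proposition uses the unit argument of Freitas and Siksek \cite{FS}.

\begin{prop}\label{prop:reducible}
If $p$ is large and $\brho_{J,\fp}$ is not absolutely irreducible, then $77\mid b$.
\end{prop}

\begin{proof}
The representation is odd, so it is a sum of two characters $\theta,\theta':G_K\to(\OK/\fp)^*$ with cyclotomic product. By Lemma \ref{lem:reduction} they are unramified outside $10p$. The eigenvalues of an inertia element at $2$ or $\fr$ on the Tate module of an abelian surface are roots of unity of degree at most $4$ over $\QQ$. Hence $\theta^{120}$ and $\theta'^{120}$ are unramified at all places not above $p$.

At the places above $p$ the representation is finite flat and $K$ is unramified. By \cite[Corollaire 3.4.4]{Raynaud}, the character of $(\OK\otimes\ZZ_p)^*$ attached to $\theta$ by class field theory is $\tau_1^{-n_1}\tau_2^{-n_2}$, where $\tau_1,\tau_2$ are the two homomorphisms $\OK\to\overline\FF_p$ and $n_1,n_2\in\{0,1\}$. If $n_1\neq n_2$, then Artin reciprocity applied to $\phi=(1+\sqrt5)/2$ shows that $p$ divides the norm of $\phi^{120}-1$. So $n_1=n_2$ for large $p$. After exchanging the characters if necessary, $\theta$ is unramified above $p$. Since $K$ has class number one, $\theta^{120}=1$.

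Suppose that $\fq\mid77$ and $\fq\nmid b$. Then $X^2-a_\fq(J)X+N\fq$ and $X^{120}-1$ have a common root modulo $\fp$. By the Weil bounds, the norm of their resultant is non-zero and absolutely bounded. This bounds $p$.
\end{proof}

\section{Proof of Theorem \ref{thm:precise}}\label{sec:proof}

For $q\in\{3,7,11\}$ with $q\nmid b$, we choose $\fq\mid q$ and define $e_q\in\{0,1,2\}$ by
\[
a_\fq(J)\equiv\pm e_q\pmod\fr .
\]
The proof compares two computations of these numbers. Proposition \ref{prop:descent} below obtains them from modularity, and Lemma \ref{lem:table} in the Appendix obtains them from the traces of $E$.

\begin{proof}[Proof of Theorem \ref{thm:precise}]
Let $p$ be large and suppose that $a\not\equiv\pm6\pmod{18}$. Proposition \ref{prop:288} shows that $F\neq288a1$. We claim that
\begin{equation}\label{eq:claim}
F=27a1\quad\text{and}\quad7\mid b .
\end{equation}
This contradicts Proposition \ref{prop:27} and so proves the theorem. There are three cases, and we use Lemma \ref{lem:E}(1) in each of them.

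\emph{Case 1: $E'[5]$ is reducible over $\QQ$.} By Lemmas \ref{lem:swan} and \ref{lem:Eprime}, $a$ is odd and $E'$ is semistable. By Lemma \ref{lem:E}(2), $F$ is $27a1$ or $54a1$. In the second case $|a_5(E)|=3$, so $E'$ is supersingular at $5$ by Lemma \ref{lem:table}(2), and $E'[5]$ is irreducible. Hence $F=27a1$. Since $E'$ is semistable, the semisimplification of $E'[5]$ is $1\oplus\omega$ \cite[\S5.4]{Serre}. If $7\nmid b$, Lemma \ref{lem:mod5} gives $\pm e_7\equiv1+7^2\equiv0$, while Lemma \ref{lem:table}(3) gives $e_7=2$. So \eqref{eq:claim} holds.

\emph{Case 2: $\brho_{J,\fp}$ is not absolutely irreducible.} Then $77\mid b$ by Proposition \ref{prop:reducible}. In particular $j(E)\equiv0\pmod{11}$, so $a_{11}(F)=0$. As $F\neq288a1$, we obtain \eqref{eq:claim}.

\emph{Case 3: neither of the above.} By Proposition \ref{prop:descent} the numbers $e_3,e_7,e_{11}$ are defined, and we apply Lemma \ref{lem:table} to each $F$.
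\begin{itemize}
\item If $F$ is $27a1$, $54a1$ or $864c1$, then $e_7=2$. This value does not occur in Proposition \ref{prop:descent}.
\item If $F$ is $96a1$, then $a$ is even and $3\mid c$ by Lemma \ref{lem:E}. So $e_3=0$ and $e_{11}\neq0$. This does not occur in Proposition \ref{prop:descent} for even $a$.
\item If $F$ is $864a1$ or $864b1$, then $e_7=1$. Proposition \ref{prop:descent} shows that $a$ is even and $e_3=1$, so $3\mid a$. By Lemma \ref{lem:E}(4) we get $a\equiv\pm6\pmod{18}$, contrary to our assumption.
\end{itemize}
Thus Case 3 does not arise.
\end{proof}

The exception in the theorem has a simple origin. For $(a,b,c)=(3,-2,1)$ the curve $E$ is a twist of $864b1$, and $C$ has good reduction outside $10$. Our comparison of traces cannot distinguish a solution from this triple.

It remains to carry out the descent, which is modelled on \cite{BCDF}.

\begin{prop}\label{prop:descent}
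Let $p$ be large. Suppose that $E'[5]$ is irreducible over $\QQ$ and that $\brho_{J,\fp}$ is absolutely irreducible. Then $b$ is prime to $3\cdot7\cdot11$, and
\[
(e_3,e_7,e_{11})=\begin{cases}(0,0,2)&\text{if $a$ is odd},\\ (1,1,0),\ (0,0,0)\text{ or }(2,0,1)&\text{if $a$ is even}.\end{cases}
\]
\end{prop}

\begin{proof}
The conductor exponents of an abelian surface over $K$ at $2$ and $\fr$ are absolutely bounded \cite{BK}. By Proposition \ref{prop:modular}, Lemma \ref{lem:reduction} and Proposition \ref{prop:LL}, there is therefore a computable finite set $\mathcal G$ of Hilbert newforms, with levels supported above $10$ and independent of the solution, such that
\[
\brho_{J,\fp}\simeq\brho_{g,\fP}
\]
for some $g\in\mathcal G$ and some prime $\fP$ of $\overline\QQ$ above $\fp$.

\emph{Step 1: from congruences to equalities.} Fix a prime $\fq\nmid10$ and let $p>N\fq$. If $\fq\mid b$, then $a_\fq(g)\equiv\pm(N\fq+1)\pmod\fP$, and the two sides are different. If $\fq\nmid b$, then $a_\fq(g)\equiv a_\fq(J)\pmod\fP$. In both cases the norm of the difference is bounded in terms of $\fq$ alone. So once $p$ is large in terms of $\fq$, we have
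\begin{equation}\label{eq:equal}
\fq\nmid b\quad\text{and}\quad a_\fq(g)=a_\fq(J).
\end{equation}
Consider the following condition on a member $h$ of $\mathcal G$, where the bar denotes conjugation in $K$:
\begin{equation}\label{eq:Qform}
a_\fq(h)\in\OK\quad\text{and}\quad a_\fq(h)\equiv a_{\bar\fq}(h)\pmod\fr\quad\text{for all }\fq\nmid10 .
\end{equation}
For each $h$ that fails it, we choose a prime $\fq$ at which it fails. These primes can be found effectively. Indeed, the Hecke field is computable, and if it lies in $K$ then the congruence compares two representations into $\GL_2(\FF_5)$ unramified outside $10$, to which the effective Chebotarev theorem applies. We take $p$ so large that \eqref{eq:equal} holds at the chosen primes, at their conjugates, and at the primes above $3,7,11$. The traces of $J$ at good primes satisfy \eqref{eq:Qform} by Lemma \ref{lem:mod5}. Hence $g$ satisfies \eqref{eq:Qform}.

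Let $I_2$ be an inertia group at $2$; it is the same for $K$ and for $\QQ$. For $x\in I_2$, the eigenvalues of $x$ in the compatible systems of $J$ and of $g$ are roots of unity of bounded order, independent of the chosen member of odd residue characteristic. They agree modulo $\fP$, so for large $p$ they are equal.

\emph{Step 2: reduction modulo $\fr$.} Let $\sigma:G_K\to\GL_2(\overline\FF_5)$ be the semisimplification of $\brho_{g,\fr}\otimes\omega$. It is unramified outside $10$, its determinant is $\omega$ and its traces lie in $\FF_5$. By \eqref{eq:Qform} it is isomorphic to its conjugate under $\operatorname{Gal}(K/\QQ)$. By \eqref{eq:equal},
\[
\Tr\sigma(\Frob_\fq)=\pm e_q\qquad(\fq\mid q,\ q=3,7,11).
\]
By Step 1 and Lemma \ref{lem:mod5}, every element of $I_2$ has the same characteristic polynomial on $\sigma$ as on $E'[5]$. If $a$ is odd, $I_2$ therefore acts unipotently, and the conductor exponent of $\sigma$ at $2$ is at most $1$. If $a$ is even, $\sigma$ and $E'[5]$ are isomorphic on wild inertia, so $\sigma$ has Swan conductor $3$. It is then irreducible at $2$ by Lemma \ref{lem:swan}, and its conductor exponent there is $5$.

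\emph{Step 3: descent to $\QQ$.} Suppose that $\sigma$ is reducible. Then $a$ is odd. The two characters of $\sigma$ are unramified at the finite places other than $\fr$, and they are tame at $\fr$. The ray class field of $K$ modulo $\fr\infty_1\infty_2$ is $\QQ(\zeta_5)$, so $\sigma=1\oplus\omega$. The three traces are $1+9$, $1+49$ and $1+11$, which gives $(0,0,2)$.

Suppose that $\sigma$ is irreducible. Since it is invariant under conjugation, it extends to $G_\QQ$. The extension is odd and unramified outside $10$, and its determinant is $\omega$ or $\omega^3$. By Proposition \ref{prop:Serre}, a twist of it by a power of $\omega$ arises from a newform $f$ of weight $w\in\{2,4,6\}$. The level of $f$ divides $2$ if $a$ is odd and equals $32$ if $a$ is even. There are no cusp forms of these weights on $\Gamma_0(2)$, so $a$ is even. As $\omega$ is quadratic on $G_K$, modulo a prime above $5$ we have
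\[
\pm e_q\equiv a_q(f)^2-2q^{w-1}\quad(q=3,7),\qquad\pm e_{11}\equiv a_{11}(f).
\]
The possible forms $f$ are listed in \S\ref{sec:forms}. Those with $a_{11}(f)=\pm48\sqrt3$ are excluded because $\sqrt3\notin\FF_5$. The forms with complex multiplication give $(1,1,0)$. The other forms of weight $4$ give $(0,0,0)$, and the remaining forms of weight $6$ give $(2,0,1)$.
\end{proof}

\section{Eliminating the CM curves}\label{sec:CM}

The curves $288a1$ and $27a1$ have complex multiplication and correspond to trivial solutions. To exclude them we use that $a^2+b^3$ is a fifth power. This makes $E^{(d)}[5]$ finite flat at every prime $q\geq5$. If $E^{(d)}[5]$ is irreducible, then by \cite{BCDT,Ribet} it arises from a weight $2$ newform whose level is its conductor, and this conductor is supported on $\{2,3\}$. We also recall that at a prime $2$ or $3$ of additive reduction, an elliptic curve and its $q$-torsion have the same conductor exponent for every prime $q\geq5$.

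\begin{prop}\label{prop:288}
The curve $F$ is not $288a1$.
\end{prop}

\begin{proof}
Suppose that it is, and let $q\equiv3\pmod4$ be a prime with $7\leq q\leq96$. Then $a_q(F)=0$. Also $\ell\nmid q+1$, because $4\mid q+1$ and $q+1<4\ell$. By \eqref{eq:KO} and the Hasse bound, $q\nmid c$ and $a_q(E)=0$.

In particular $\Frob_7$ has the irreducible characteristic polynomial $X^2+2$ on $\brho=E^{(d)}[5]$. So $\brho$ is irreducible and arises from a newform $f=\sum a_n(f)e^{2\pi inz}$ of level $288$. We have $a_2(f)=a_3(f)=0$, and $a_q(f)\equiv0$ modulo a prime above $5$ for the primes $q$ just considered. Every $n\equiv3\pmod4$ contains a prime $q\equiv3\pmod4$ to an odd power. Hence $f$ and its twist by the character $\chi_{-4}$ of $\QQ(i)$ have congruent coefficients for $n\leq96$. Both forms lie in $S_2(\Gamma_0(288))$, whose Sturm bound \cite{Sturm} is $96$. We conclude that $\brho\simeq\brho\otimes\chi_{-4}$.

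It follows that $\brho$ is induced from $\QQ(i)$, and so $\brho(G_{\QQ(i)})$ is abelian. This group contains $\brho(\Frob_{13})$, whose trace is $\pm a_{13}(F)\in\{\pm4,\pm6\}$. The characteristic polynomial $X^2\pm X+3$ has distinct roots in $\FF_5$. Thus the centralizer of $\brho(G_{\QQ(i)})$ is a split Cartan subgroup, and $\brho(G_\QQ)$ normalizes it. By Proposition \ref{prop:Lemos} the image of $G_\QQ$ on $E^{(d)}[\ell]\simeq F[\ell]$ is $\GL_2(\FF_\ell)$. This is impossible because $F$ has complex multiplication.
\end{proof}

This argument does not work for $27a1$, since $5$ is inert in $\QQ(\sqrt{-3})$. Instead we construct one more Frey curve from the modular curve of level $5$.

\begin{lem}\label{lem:sextic}
Suppose that $F=27a1$ and $7\mid b$. Then there are coprime integers $u,v$ and elements $A,B\in\ZZ[1/30]$, with $B$ and $A^2-4B$ units, such that the following holds for $Q=u^6+Au^3v^3+Bv^6$. We have $uvQ\neq0$ and $7\mid v$, and for every prime $q\geq7$ the valuations $v_q(v)$ and $v_q(Q)$ are divisible by $p$.
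\end{lem}

\begin{proof}
Since $E^{(d)}[\ell]$ is unramified at $2$, the curve $E^{(d)}$ is semistable there. Multiplicative reduction would require $\ell$ to divide $v_2(j(E))=6-5v_2(c)$, which it does not. So the reduction at $2$ is good, and the conductor exponent at $3$ is $3$. Moreover $a_5(E)=0$, so $E^{(d)}[5]$ is irreducible. There is only one newform of weight $2$ and level $27$, and hence $E^{(d)}[5]\simeq F[5]$.

The curve $F$ is $3$-isogenous to $Y^2+Y=X^3$, and $3$ is not a square modulo $5$. So for one of these two curves, say $F_0$, there is an isomorphism $F_0[5]\simeq E^{(d)}[5]$ that respects the Weil pairing. Both curves have $j=0$.

Let $\mathcal X$ be the twist of $X(5)$ classifying elliptic curves together with such an isomorphism. It is smooth and proper of genus $0$ over $\ZZ[1/30]$, and $E^{(d)}$ gives a point $P\in\mathcal X(\QQ)$. The map $j:\mathcal X\to\mathbb P^1$ is finite of degree $60$. Over $\ZZ[1/30]$ its fibre above $0$ is three times a finite \'etale divisor $\mathcal D$ of degree $20$ (see \cite{KM}). Geometrically, $j$ is the quotient by
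\[
G=\SL(F_0[5])/\{\pm1\}\simeq A_5.
\]
The group $G_\QQ$ acts on $G$ by conjugation through $\PGL(F_0[5])\simeq S_5$. The rational point $O=(F_0,\mathrm{id})$ lies on $\mathcal D$, and its stabilizer $T\subset G$ is Galois stable of order $3$. Thus $\mathcal D(\overline\QQ)=G/T$ as a Galois set.

The group $T$ has index $2$ in its normalizer in $G$, and the non-trivial coset gives a second rational point $O'$ of $\mathcal D$. The sections $O,O'$ are disjoint because $\mathcal D$ is \'etale. So we may identify $\mathcal X$ with $\mathbb P^1$ over $\ZZ[1/30]$ in such a way that $\{O,O'\}=\{0,\infty\}$. Then $T$ acts by cube roots of unity.

Exactly two subgroups of $G$ isomorphic to $A_4$ contain $T$. Their union contains six cosets of $T$ other than $T$ itself. These form a Galois stable subset of $\mathcal D\setminus\{O,O'\}$ consisting of two $T$-orbits. It is therefore cut out by a form $U^6+AU^3V^3+BV^6$. Since $\mathcal D$ is \'etale, $A,B\in\ZZ[1/30]$ and both $B$ and $A^2-4B$ are units. The divisor $\mathcal D$ is cut out by
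\[
H=UV(U^6+AU^3V^3+BV^6)R(U,V),
\]
where no two of the four factors have a common zero in characteristic $q\geq7$. Write $P=(u:v)$ with $u,v$ coprime. As $j(E)=1728b^3/c^5$, we have $H(u,v)\neq0$ and $v_q(H(u,v))=v_q(b)$ for all $q\geq7$. This gives the assertion about valuations.

Finally, $7\mid b$, so $P$ reduces to a point of $\mathcal D(\FF_7)$. Such a point corresponds to a coset $gT$ fixed by the image $\varphi\in S_5$ of $\Frob_7$. The characteristic polynomial of $\Frob_7$ on $F_0[5]$ is $X^2\pm X+2$, so $\varphi$ has order $6$. It lies in the normalizer $S_3\times S_2$ of $T$ in $S_5$, in which the square of any element of order $6$ generates $T$. The condition $\varphi g\varphi^{-1}\in gT$ gives $g^{-1}\varphi g\in T\varphi$. Hence $\varphi^2$ and $g^{-1}\varphi^2g$ both generate $T$, and $g$ normalizes $T$. So $P$ reduces to $O$ or $O'$. We choose the coordinate so that this point is $\infty$, and then $7\mid v$.
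\end{proof}

\begin{prop}\label{prop:27}
If $p$ is large and $F=27a1$, then $7\nmid b$.
\end{prop}

\begin{proof}
Suppose that $7\mid b$. With the notation of Lemma \ref{lem:sextic}, put $W=2u^3+Av^3$, so that $W^2-4Q=(A^2-4B)v^6$. The elliptic curve
\[
E'':Y^2=X(X^2+WX+Q)
\]
has $\Delta=16(A^2-4B)v^6Q^2$ and $c_4=16(W^2-3Q)$. No prime $q\geq7$ divides both, since $v$ and $Q$ are coprime. So $E''$ is semistable at every $q\geq7$, with $p\mid v_q(\Delta)$, and it has multiplicative reduction at $7$.

For $p>163$ the module $E''[p]$ is irreducible \cite{Mazur}. By \cite{BCDT,Ribet} it arises from a weight $2$ newform $h$ of level dividing $2^8\cdot3^5\cdot5^2$. Comparing traces at $7$, we see that $p$ divides the norm of $a_7(h)^2-8^2$. This norm is non-zero and absolutely bounded, so $p$ is bounded.
\end{proof}

\section{The remaining exponents}\label{sec:small}

Let $p_0\geq37$ exceed all the bounds on $p$ obtained above.

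\begin{proof}[Proof of Theorem \ref{thm:main}]
A primitive solution of \eqref{eq:main} gives the primitive solution $(a,b,c)=(x^k,\pm y^m,\pm z^n)$ of \eqref{eq:ico}. Let $p$ and $\ell$ be the largest prime factors of $m$ and $n$. If $p>p_0$ and $\ell>37$, then Theorem \ref{thm:precise} gives $v_3(x^k)=1$, which is impossible. This proves the first assertion.

Otherwise $(a,b,c)$ comes from a primitive solution of \eqref{eq:GFE} of signature $(2,3p,5)$ with $p\leq p_0$, or of signature $(2,3,5\ell)$ with $\ell\leq37$. There are finitely many such signatures, and in each of them the reciprocals have sum less than $1$. By \cite{DG} there are finitely many triples $(a,b,c)$. Mih\u ailescu's theorem \cite{Mih} shows that $|x|,|y|,|z|>1$, so each triple arises from finitely many $(x,y,z,k,m,n)$.
\end{proof}

Among triples of primes with at most one entry equal to $2$, the triple $(2,3,5)$ was the only one for which this finiteness did not follow from \cite{DG}, \cite{BCDY} and Euler's theorem.

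\begin{cor}
Let $r,s,t$ be primes, at most one of which is $2$. Then $x^{rk}+y^{sm}=z^{tn}$ has only finitely many primitive solutions $(x,y,z,k,m,n)$ with $k,m,n\geq2$.
\end{cor}

\begin{proof}
If $1/r+1/s+1/t<1$, we use \cite{DG} and \cite{Mih} as above. Up to order, the other triples are $(3,3,3)$, $(2,3,3)$ and $(2,3,5)$. The first has no primitive solutions by Euler. The second leads to $x^3+y^3=z^{2k}$, which has no primitive solutions for $k\geq2$ by \cite{BCDY}. The third is Theorem \ref{thm:main}.
\end{proof}

\section{Appendix}\label{sec:appendix}

\subsection{Point counts}
Let $q$ be an odd prime not dividing $abc$, and put $t=c^5/a^2\in\FF_q\setminus\{0,1\}$. Modulo $q$, the curve $E'$ is a quadratic twist of $Y^2=X(X^2+2X+t)$. For $q\geq5$, the curve $E$ is a quadratic twist of $Y^2=X^3+(t-1)(3X-2)$. For $q=3$ we have $t=2$ and $|a_3(E')|=2$. For the next three primes, counting points gives the following values.
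\[
\begin{array}{c|ccc|ccccc|ccccccccc}
q&\multicolumn{3}{c|}{5}&\multicolumn{5}{c|}{7}&\multicolumn{9}{c}{11}\\ \hline
t&2&3&4&2&3&4&5&6&2&3&4&5&6&7&8&9&10\\ \hline
|a_q(E)|&1&3&2&1&2&3&4&2&1&4&2&6&3&3&5&2&4\\
|a_q(E')|&2&0&2&4&2&0&2&4&2&4&4&0&6&0&4&4&2
\end{array}
\]

\begin{lem}\label{lem:table}
The following hold.
\begin{enumerate}
\item Let $3\nmid b$. Then $e_3=0$ if $3\mid c$, $e_3=1$ if $3\mid a$, and $e_3=2$ otherwise.
\item If $|a_5(E)|=3$, then $E'$ has good supersingular reduction at $5$.
\item Let $7\nmid b$. Then $e_7=2$ if $|a_7(E)|=1$, and $e_7=1$ if $|a_7(E)|=3$.
\item If $|a_{11}(E)|=4$, then $11\nmid b$ and $e_{11}\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
If $q\nmid bc$, Lemma \ref{lem:mod5} gives $\pm e_q\equiv a_q(E')^2-2q\pmod5$ for $q=3,7$, and $\pm e_{11}\equiv a_{11}(E')\pmod5$.

If $3\mid c$, then $C$ reduces to $Y^2=\delta(X^5+2a)$. This curve has $10$ points over $\FF_9$, so $e_3=0$ by \eqref{eq:count}. If $3\mid a$, then $a_3(E')=0$ and $e_3=1$. Otherwise $|a_3(E')|=2$ and $e_3=2$. This proves (1).

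Let $q\in\{5,7,11\}$, so that $q\nmid c$. If $q\mid a$, then $j(E)\equiv1728$, so $a_q(E)$ is even for $q=5$ and zero for $q=7,11$. If $q\mid b$, then $j(E)\equiv0$, so $a_q(E)=0$ for $q=5,11$. Hence the hypotheses of (2), (3) and (4) imply $q\nmid abc$, and the conclusions can be read from the table.
\end{proof}

\subsection{Newforms of level $32$}\label{sec:forms}
The new subspaces of $S_w(\Gamma_0(32))$ have dimensions $1,3,5$ for $w=2,4,6$. Each contains one newform with complex multiplication by $\QQ(i)$, for which $a_3=a_7=a_{11}=0$. The other six newforms make up three pairs of twists by $\chi_{-4}$, with the following coefficients \cite{LMFDB}.
\[
\begin{array}{c|c}
w&(a_3,a_7,a_{11})\\ \hline
4&\pm(8,\ 16,\ -40)\\
6&\pm(8,\ 208,\ 536)\\
6&\pm16\sqrt3\,(1,\ -6,\ 3)
\end{array}
\]
These values can be checked by hand. The first pair is
\[
\frac{\eta(4z)^{10}}{\eta(8z)^2}\pm8\,\frac{\eta(8z)^{10}}{\eta(4z)^2},
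\]
and the second is the product of the first with $2E_2(8z)-E_2(4z)$, where $E_2$ is the weight $2$ Eisenstein series with constant term $1$. In the third pair, the terms of index $3$ modulo $4$ add up to $\pm16\sqrt3\,\eta(4z)^6\eta(8z)^6$.

\end{document}
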